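# The Bateman–Horn conjecture over $\mathbb F_q[t]$ for large fixed $q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bateman–Horn conjecture over $\mathbb F_q[t]$, with a power-saving error term, for every separable system of polynomials of total degree $d$ and every prime power $q>q_0(d)$. There is no condition on the characteristic. For such fields this gives the Hardy–Littlewood prime tuples conjecture and the expected number of prime values of polynomials of degree three and higher.

## 1. Introduction

Let $F_1,\dots,F_k\in\mathbb F_q[t,X]$ have degrees $d_j\ge1$ in $X$. We assume throughout that $F=F_1\cdots F_k$ is separable in $X$, and put $d=\sum d_j$. Let $A_j(t)$ be the leading coefficient of $F_j$, let $c_j=\deg A_j$, and put $c=\sum c_j$.

Write $\mathcal M_n$ for the monic polynomials of degree $n$, and assume $n>\max_j\deg_tF_j$. For $f\in\mathcal M_n$, the polynomial $F_j(f)=F_j(t,f(t))$ has degree $D_j=d_jn+c_j$, and its leading coefficient $\alpha_j$ does not depend on $f$. Put $D=\sum D_j$.

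Suppose the $F_j$ are irreducible in $\mathbb F_q[t,X]$. The function field form of the Bateman–Horn conjecture [BH] predicts that, for fixed $q$ and $n\to\infty$,
$$
\#\{f\in\mathcal M_n:\text{ all }F_j(f)\text{ are irreducible}\}\sim\frac{\mathfrak S\,q^n}{D_1\cdots D_k},
\qquad
\mathfrak S=\prod_P\frac{1-\rho(P)/|P|}{(1-1/|P|)^k}.
$$
Here $P$ runs over the monic irreducibles in order of degree, $|P|=q^{\deg P}$, and $\rho(P)$ counts the roots of $F$ modulo $P$. Separability cannot be dropped [CCG].

### Previous results

- In the different limit where $n$ is fixed and $q\to\infty$, the analogous formula is due to Bary-Soroker [BS] for prime tuples and to Entin [En] for higher degrees.
- For fixed $q$, Pollack [Po] found sparse infinite sequences of prime specializations for certain $F\in\mathbb F_q[X]$.
- For fixed $q$ of odd characteristic $p$, Sawin and Shusterman proved the twin prime asymptotic for $q>685090p^2$ [SS1]. They also treated one monic quadratic for $q>2^{10}3^2e^2p^4$, and proved cancellation in $\sum\mu(F(f))$ for $q>4e^2d^2p^2$ [SS2].
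- Gou, Wang and Xu [GWX] recently approached Landau's problems and the two-point Chowla conjecture through ratios of $L$-functions, with a function field treatment for odd $q>10^{200}$. These problems have $d\le2$.

To my knowledge, the asymptotic was not known over any fixed field for prime triples or for general cubics.

### New results

Put
$$C_d=(2d+3)^{4d+2},\qquad q_0(d)=C_d^{\,4d(d+2)}.$$

**Theorem 1.** *Let $q>q_0(d)$ be any prime power and let the $F_j$ be irreducible. Then $\mathfrak S>0$, and there is $\delta=\delta(q,d)>0$ such that*
$$
\#\{f\in\mathcal M_n:\text{ all }F_j(f)\text{ are irreducible}\}
=\frac{\mathfrak S\,q^n}{D_1\cdots D_k}+O_{q,F}\big(q^{(1-\delta)n}\big).
$$

The main new range is $d\ge3$. It includes prime $k$-tuples $f+h_1,\dots,f+h_k$ for any distinct $h_j\in\mathbb F_q[t]$. Prime fields and fields of characteristic two are allowed. The conjecture for small $q$ remains open.

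Wu and Zhu [WZ] count irreducibles on a hyperplane $\lambda(f)=a$ by showing that the pairing $(A,B)\mapsto\lambda(AB)$ has full rank, which makes the hyperplane condition independent of divisibility conditions. We take this property as our hypothesis in Theorem 2.

Let $\kappa=\overline{\mathbb F}_q$, and let $V_s=H^0(\mathbb P^1_\kappa,\mathcal O(s))$ be the polynomials of degree at most $s$. Let $W=f_*+W_0\subset\mathcal M_n$ be an affine subspace of dimension $w$ defined over $\mathbb F_q$, with $W_0\subset V_{n-1}$.

**Definition.** For $0\le m\le n-1$, we say that $W$ has *level $m$* if, for each nonzero linear form $\lambda$ on $V_{n-1}$ that vanishes on $W_0$, the pairing $\lambda(AB)$ on $V_m\times V_{n-1-m}$ has rank $m+1$.

**Theorem 2.** *Let $q$ be any prime power and let $W$ have level $m$. Put $\mathcal E=C_d^{\,n}q^{\,w-m/(4d(d+2))}$. Then*
$$\sum_{f\in W(\mathbb F_q)}\prod_j\mu(F_j(f))\ll\mathcal E.$$
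*If the $F_j$ are irreducible, then*
$$\#\{f\in W(\mathbb F_q):\text{ all }F_j(f)\text{ are irreducible}\}=\frac{\mathfrak S\,q^w}{D_1\cdots D_k}+O(\mathcal E).$$
*The implied constants depend only on $q$ and the $F_j$.*

The space $\mathcal M_n$ has level $n-1$ vacuously, and this case gives Theorem 1. For odd $q$, the central-coefficient hyperplanes of Wu and Zhu have level $\lfloor(n-1)/2\rfloor$ by [WZ, Lemma 4.1]. So the Bateman–Horn asymptotic holds on each of them when $q>q_0(d)^2$.

### Method

For $\mathbf i=(i_1,\dots,i_k)$ with $0\le i_j\le D_j$, put $i=\sum i_j$ and
$$
T_{\mathbf i}=\sum_{f\in W(\mathbb F_q)}\ \prod_j\ \sum_{\substack{e_j\in\mathcal M_{i_j}\\ e_j\mid F_j(f)}}\mu(e_j).
$$
For $i\le m$, the full-rank property evaluates $T_{\mathbf i}$ exactly. For $i>m$ we use the property a second time, in families, to show that the singularities attached to different points of $\mathbb P^1$ are independent.

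A Lefschetz argument then moves the problem to a subvariety at infinity on which $e_1\cdots e_k$ has many zeros of multiplicity greater than $d$. Each such zero raises the lowest degree of local cohomology by one. This gives vanishing in a range linear in $m$.

The sheaf-theoretic treatment of $\mu$ follows Sawin [Sa]. Artin vanishing is combined with local tensor decompositions in [SS2]. Lemma 4 is a standard form of the Lefschetz theorem for special linear sections (compare [GM]). Section 5 adapts the methods of Katz [Ka2] and Wan–Zhang [WaZ].

## 2. Preliminaries

Geometry is over $\kappa$. Coefficients are $\overline{\mathbb Q}_\ell$ with $\ell\nmid q$, and Tate twists are omitted. We use the following standard theorems.

**(A) Artin vanishing** [BBD, §4.1]. If $u$ is an affine morphism, then $Ru_!$ preserves ${}^pD^{\ge a}$.

**(B) Deligne's weak Lefschetz theorem** [Ka1, Appendix]. Let $\mathcal F$ be a constructible sheaf on a projective variety $X$, and let $X'$ be a general hyperplane section. The Gysin map $H^{l-2}(X',\mathcal F)\to H^l(X,\mathcal F)$ is surjective for $l>\dim X$.

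**(C) Nearby cycles.** Let $z:B\to\mathbb A^1$ be of finite type, let $o\in z^{-1}(0)$, and let $\iota:B[1/z]\to B$ be the inclusion. The Milnor fibre $\Omega$ is the geometric generic fibre of the map of strict localizations $B_{(o)}\to\mathbb A^1_{(0)}$. For a complex $K$ on $B[1/z]$, put $\Psi_o(K)=R\Gamma(\Omega,K)$. Then
$$(R\iota_*K)_o=R\Gamma(I,\Psi_o(K)),$$
where $I$ is the inertia group at $0$. The complex $\Psi_o(K)$ is unchanged by smooth pullback. On a fibre product over $\mathbb A^1$, Gabber's Künneth formula [Il, Théorème 4.7] gives
$$\Psi_{(o,o')}(K\boxtimes K')=\Psi_o(K)\otimes\Psi_{o'}(K').$$
If $z$ is smooth at $o$, then $\Omega$ is integral and normal.

We write $\mathcal G^\vee=R\mathcal Hom(\mathcal G,\overline{\mathbb Q}_\ell)$. This operation commutes with smooth pullback and with external products over a field [BBD, §4.2].

**Lemma 3.** *If $W$ has level $m$, then $W_0\to H^0(E,\mathcal O(n-1))$ is surjective for every effective divisor $E$ on $\mathbb P^1$ of degree at most $m$.*

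*Proof.* After enlarging $E$, assume $E=\operatorname{div}A$ with $A\in V_m$. The target is $V_{n-1}/AV_{n-1-m}$. If the map is not onto, some $\lambda\ne0$ kills both $W_0$ and $AV_{n-1-m}$. This contradicts the definition. ∎

**Lemma 4.** *Let $X$ be projective and $K\in{}^pD^{\ge a}(X)$. Let $H$ be the zero scheme of any section of an ample line bundle. Then $K|_H\in{}^pD^{\ge a-1}(H)$, and $H^l(X,K)\to H^l(H,K)$ is injective for $l<a$.*

*Proof.* Both $X\setminus H$ and its inclusion $u$ into $X$ are affine. Apply (A) to the triangle $u_!u^*K\to K\to K|_H$. ∎

**Sign sheaves.** Let $\operatorname{Div}^s=\mathbb P(V_s)=(\mathbb P^1)^s/S_s$. Let $\mathcal S_s$ be the sign-isotypic summand of the direct image of the constant sheaf from $(\mathbb P^1)^s$.

This sheaf is zero at nonreduced divisors. On reduced divisors it is the rank one local system given by the sign of the permutation of the points. Its Frobenius trace at $e\in\mathcal M_s$ is therefore $(-1)^s\mu(e)$. On pairs of disjoint divisors, $\mathcal S_{s+s'}$ pulls back under addition to $\mathcal S_s\boxtimes\mathcal S_{s'}$.

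For a family $E$ of effective divisors on $\mathbb P^1$ over a base $B$, let $\operatorname{Sub}^s(E)\to B$ be the finite scheme of subdivisors of degree $s$. Write $\bigwedge^sE$ for the direct image of $\mathcal S_s$ on $B$. Its formation commutes with base change. Where $E$ is reduced, it is the $s$-th exterior power of the permutation local system of $E$.

## 3. The vanishing theorem

Put
$$r=\Big\lfloor\frac{m-c}{2d(d+2)}\Big\rfloor,\qquad N=(d+2)r-1.$$
Theorem 2 is trivial for bounded $m$, so assume $r\ge1$. Then
$$6\le 2d(N+1)+c\le m\le w.\tag{1}$$
In Sections 3–5 we fix $\mathbf i$ with $i>m$.

### Compactification

Compactify $W$ to $\mathbb P=\mathbb P(\kappa\oplus W_0)$, with coordinates $(z:g)$ and $f=f_*+g/z$. Put
$$\Phi_j(z,g)=z^{d_j}F_j(f_*+g/z)=\sum_sB_{j,s}\,g^sz^{d_j-s}\in V_{D_j},\qquad\Phi=\prod_j\Phi_j.$$
Here $g\in V_{n-1}$ and $B_{j,s}\in V_{D_j-s(n-1)}$. Thus the restriction of $\Phi_j(z,g)$ to a divisor $E$ depends only on $z$ and $g|_E$. No $\Phi_j$ is the zero form at any point of $\mathbb P$, and
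$$\operatorname{div}\Phi(0,g)=\Delta+d\operatorname{div}g,\tag{2}$$
where $\Delta$ is the divisor of $\prod A_j\in V_{c+d}$. It has degree $c+d$ and contains $\infty$.

Let $\Sigma_0\subset\mathbb P^1$ consist of the support of $\Delta$ and the zeros of the discriminant of $F$. For $x\notin\Sigma_0$, there are *branches* $y_1,\dots,y_d$ in the henselian local ring at $x$, with distinct values at $x$, such that
$$\Phi(z,g)=A_1\cdots A_k\prod_{s=1}^d(g-zy_s).\tag{3}$$
Exactly $d_j$ of these factors come from $\Phi_j$.

Let $Y$ be the fibre product over $\mathbb P$ of the schemes $\operatorname{Sub}^{i_j}(\operatorname{div}\Phi_j)$. It is finite over $\mathbb P$. We write its points as $((z:g),e_1,\dots,e_k)$ and put $e=\sum e_j$. Let $\mathcal S=\bigotimes_j\mathcal S_{i_j}$ on $Y$, and let $\iota:Y^\circ\to Y$ be the open part where $z\ne0$. The trace formula gives
$$T_{\mathbf i}=(-1)^i\sum_l(-1)^l\operatorname{Tr}\big(\mathrm{Frob}_q\mid H^l_c(Y^\circ,\mathcal S)\big).\tag{4}$$

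**Theorem 5.** *$H_c^{2w-l}(Y^\circ,\mathcal S)=0$ for $l<r$.*

Let $\mathbb D$ denote Verdier duality on $Y^\circ$, and put
$$\mathcal K=R\iota_*(\mathbb D\mathcal S)[-2w].$$
Since $\dim Y^\circ\le w$, we have $\mathcal S\in{}^pD^{\le w}$. Since $R\iota_*$ is left t-exact,
$$\mathcal K\in{}^pD^{\ge w}(Y),\qquad H^l(Y,\mathcal K)=H_c^{2w-l}(Y^\circ,\mathcal S)^*.\tag{5}$$

### A linear space at infinity

For $0\neq g\in W_0$, let $\Sigma(g)$ be the union of $\Sigma_0$ and the set of multiple zeros of $g$.

**Lemma 6.** *A general linear subspace $L\subset\mathbb P(W_0)=\{z=0\}$ of dimension $N$ has the following properties.*

*(a) For each $g\in L$, the part of $\operatorname{div}g$ supported on $\Sigma(g)$ has degree at most $2N$.*

*(b) The divisors of two distinct points of $L$ have common part of degree at most $2N$.*

*Proof.* (a) For an effective divisor $G$, put $\epsilon(G)=\deg G-\#(\operatorname{supp}G\setminus\Sigma_0)$. If $G$ has no simple point outside $\Sigma_0$, then $\deg G\le2\epsilon(G)$. So if (a) fails for $g$, then $\epsilon(\operatorname{div}g)\ge N+1$.

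Take a minimal $G\le\operatorname{div}g$ with $\epsilon(G)\ge N+1$. It has $\epsilon(G)=N+1$ and no simple point outside $\Sigma_0$. Hence $\deg G\le2N+2\le m$. Such divisors of degree $\gamma$ move in families of dimension $\gamma-N-1$, and by Lemma 3 each imposes $\gamma$ independent conditions on $g$. The bad $g$ therefore have codimension at least $N+1$, and a general $L$ avoids them.

(b) Obtain $L$ from a general linear map $\kappa^{N+1}\to W_0$. Two distinct points of $\mathbb P^N$ and a divisor of degree $2N+1$ depend on $4N+1$ parameters. By Lemma 3, the vanishing of both images on that divisor imposes $4N+2$ independent conditions on the map. ∎

Fix such an $L$. The next proposition is proved in Section 4.

**Proposition 7.** *Let $y\in Y$ lie over $L$. Suppose that its divisor $e$ has multiplicity greater than $d$ at $r$ distinct points outside $\Sigma_0$. Then $H^l(\mathcal K_y)=0$ for $l<r$.*

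*Proof of Theorem 5.* The preimage $Y_L$ of $L$ is cut out of $Y$ by $w-N$ sections of the pullback of $\mathcal O_{\mathbb P}(1)$, which is ample.

The map $e:Y_L\to\operatorname{Div}^i$ is finite. Indeed, suppose one divisor $e$ occurs over two distinct points of $L$. Then (2), Lemma 6(b) and (1) give $i\le c+d+2dN\le m$, a contradiction. So the pullback of $\mathcal O_{\operatorname{Div}^i}(1)$ is ample on $Y_L$.

Choose distinct points $a_1,\dots,a_r\notin\Sigma_0$. The condition
$$e\ge(d+1)(a_1+\dots+a_r)$$
defines a subscheme $Z\subset Y_L$, cut out by $r(d+1)$ sections of this ample bundle.

In total we have made $w-N+r(d+1)=w-r+1$ cuts. By (5) and repeated use of Lemma 4, the map $H^l(Y,\mathcal K)\to H^l(Z,\mathcal K)$ is injective for $l<r$. By Proposition 7, $\mathcal K|_Z$ has no cohomology sheaves in degrees below $r$. So these groups vanish, and (5) finishes the proof. ∎

## 4. Proof of Proposition 7

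### Step 1. Localization

Let $y$ lie over $(0:g_0)$. We work near $o=(0,g_0)$ on the punctured cone in $\mathbb A^1\times W_0$, which is smooth over $\mathbb P$.

By Hensel's lemma, on a small étale neighbourhood $B$ of $o$ we have
$$\operatorname{div}\Phi_j=\sum_xE_{j,x},$$
where $E_{j,x}$ specializes at $o$ to a multiple of the point $x$. The divisors $E_x=\sum_jE_{j,x}$ are pairwise disjoint. Put $i_{j,x}=\operatorname{ord}_xe_j$.

The fibre product of the schemes $\operatorname{Sub}^{i_{j,x}}(E_{j,x})$ is open and closed in $Y\times_{\mathbb P}B$, and $y$ is its only point over $o$. The direct image of $\mathcal S$ from this piece is
$$\mathcal G=\bigotimes_x\mathcal G_x,\qquad\mathcal G_x=\bigotimes_j\bigwedge\nolimits^{i_{j,x}}E_{j,x}.$$
Finite direct image commutes with duality and with $R\iota_*$, and $B$ is smooth. So (C) gives $\mathcal K_y=R\Gamma(I,\Psi_o(\mathcal G^\vee))$. It suffices to show that $\Psi_o(\mathcal G^\vee)$ lies in degrees $\ge r$.

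Let $x\notin\Sigma_0$ and $\nu=\operatorname{ord}_xg_0$. After shrinking $B$, the factorization (3) gives
$$E_x=R_1+\dots+R_d,\tag{6}$$
where $R_s$ is the zero divisor of $g-zy_s$ near $x$. Each $R_s$ has degree $\nu$. The $R_s$ are pairwise disjoint where $z\ne0$, because the differences $y_s-y_{s'}$ are units.

If $\nu=1$, the $R_s$ are sections, so $\mathcal G_x$ is constant on $B[1/z]$. Thus only the points of $\Sigma=\Sigma(g_0)$ give nonconstant factors.

### Step 2. The local factors are independent

By (2), Lemma 6(a) and (1),
$$\sum_{x\in\Sigma}\deg E_x\le c+d+2dN\le m.\tag{7}$$

For $x\in\Sigma$, let $M_x$ be the scheme over $\mathbb A^1$ of tuples $(z,E_1,\dots,E_k,\gamma)$ such that:

- $E_j$ is an effective divisor of the same degree as $E_{j,x}$;
- $\gamma\in H^0(\sum_jE_j,\mathcal O(n-1))$;
- $\Phi_j(z,\gamma)$ vanishes on $E_j$ for each $j$.

The sheaf $\mathcal G_x$ is pulled back from $M_x$ by the map $(z,g)\mapsto(z,(E_{j,x})_j,g|_{E_x})$.

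*Claim.* For each nonempty $\Sigma'\subset\Sigma$, the map from $B$ to the fibre product $\prod_{x\in\Sigma'}M_x$ over $\mathbb A^1$ is smooth at $o$.

To see this, let $B'$ classify a pair $(z,g)$ together with divisors $E'_{j,x}$ of the given degrees, for $x\in\Sigma'$, subject to two conditions: $\Phi_j(z,g)$ vanishes on $E'_{j,x}$, and the sums $E'_x=\sum_jE'_{j,x}$ are pairwise disjoint.

At the image of $o$, each $E'_{j,x}$ is disjoint from the rest of $\operatorname{div}\Phi_j$. By Hensel's lemma, $B'\to\mathbb A^1\times W_0$ is étale there, and so $B\to B'$ is étale at $o$. A fibre of $B'\to\prod M_x$ consists of the $g\in W_0$ with prescribed restriction to $\sum_xE'_x$. By (7) and Lemma 3, $B'$ is an affine-space bundle over the open set where the $E'_x$ are disjoint. This proves the claim.

Apply (C) and the claim, first with $\Sigma'=\Sigma$ and then with each singleton. We obtain
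$$\Psi_o(\mathcal G^\vee)\cong V\otimes\bigotimes_{x\in\Sigma}\Psi_o(\mathcal G_x^\vee),\tag{8}$$
where the vector space $V$ comes from the constant factors. Every factor in (8) lies in degrees $\ge0$.

Now let $a\notin\Sigma_0$ satisfy $\operatorname{ord}_ae>d$. By (2), $\nu=\operatorname{ord}_ag_0\ge2$, so $a\in\Sigma$. There are at least $r$ such points. It therefore remains to prove
$$H^0\big(\Psi_o(\mathcal G_a^\vee)\big)=0.\tag{9}$$

### Step 3. Local monodromy

Write $E_a=R_1+\dots+R_d$ as in (6), and let $\Omega$ be the Milnor fibre of $B$ at $o$.

The map $(z,R_s):B\to\mathbb A^1\times\operatorname{Div}^\nu$ is smooth at $o$. Indeed, if $g_0=(t-a)^\nu u$, its derivative in the $g$ directions is $\dot g\mapsto\dot g/u\bmod(t-a)^\nu$. This is onto by Lemma 3, as $\nu\le2N\le m$. In particular $R_s$ is reduced at the generic point of $\Omega$.

Let $\Gamma\subset(S_\nu)^d$ be the Galois group of the points of $R_1,\dots,R_d$ over the function field of $\Omega$. We show that $\Gamma=(S_\nu)^d$.

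*The projections are onto.* The scheme $B\times_{\operatorname{Div}^\nu}(\mathbb P^1)^\nu$ of orderings of $R_s$ has a single point over $o$, and it is smooth over $\mathbb A^1$ there. Its Milnor fibre $\Omega_s$ is therefore integral and normal. Since $\Omega_s\to\Omega$ is generically an $S_\nu$-torsor, $\Gamma$ surjects onto the $s$-th factor.

*There is a point $\xi\in\Omega$ where $R_s$ is nonreduced and every other $R_{s'}$ is reduced.* Consider the linear space
$$H_s=\{(z,g):g\equiv zy_s\bmod(t-a)^2\}.$$
It contains $o$. By Lemma 3 it has dimension $w-1$ and maps onto the $z$-line.

For $z\ne0$, a multiple zero of $\Phi(z,g)$ at a point $b\notin\Sigma_0\cup\{a\}$ requires $g\equiv z\tilde y\bmod(t-b)^2$ for one of the $d$ branches $\tilde y$ at $b$. For fixed $(z,b,\tilde y)$, the congruences at $a$ and $b$ are four independent conditions on $g$. So the points of $H_s$ with such a zero form a set of dimension at most $2+(w-4)<w-1$.

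The generic point of $H_s$ avoids this set. It specializes to $o$ and has $z\neq0$, so it lifts to a point $\xi\in\Omega$. At $\xi$ we have $R_s\ge2a$. Every other $R_{s'}$ avoids $a$ and $\Sigma_0$, and hence is reduced.

*Conclusion.* An inertia group of $\Gamma$ at $\xi$ maps onto the stabilizer of a geometric point of $\Omega_{s'}$ above $\xi$, for each $s'$. That stabilizer is trivial for $s'\ne s$ and contains a transposition for $s'=s$. So $\Gamma$ contains an element that is a transposition in the $s$-th factor and trivial elsewhere. Its conjugates under $\Gamma$ generate the $s$-th factor. Hence $\Gamma=(S_\nu)^d$.

### Step 4. No invariants

The group in (9) is $\operatorname{Hom}_\Omega(\mathcal G_a,\overline{\mathbb Q}_\ell)$. As $\Omega$ is integral, a map to the constant sheaf is determined by its generic stalk. That stalk is a $\Gamma$-invariant linear form on a direct summand of
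$$\bigwedge\nolimits^{\operatorname{ord}_ae}\Big(\bigoplus_{s=1}^d\overline{\mathbb Q}_\ell^{\,\nu}\Big)=\bigoplus_{b_1+\dots+b_d=\operatorname{ord}_ae}\ \bigotimes_{s=1}^d\bigwedge\nolimits^{b_s}\overline{\mathbb Q}_\ell^{\,\nu}.$$
Since $\operatorname{ord}_ae>d$, every term has some $b_s\ge2$. Each standard basis vector is therefore negated by a transposition in $\Gamma$, and every invariant form is zero. This proves (9) and Proposition 7. ∎

## 5. Betti numbers

**Lemma 8.** *Let $\Pi=\prod_{j=1}^s\operatorname{Div}^{n_j}$ have dimension $M$. Let $\mathcal S$ be an external product of constant sheaves and sign sheaves. Let $Q$ be a section of $\mathcal L=\mathcal O(v_1,\dots,v_s)$, with $1\le v_j\le v$, and put $U=\{Q\ne0\}$. Then*
$$\sum_l\dim H_c^l(U,\mathcal S)\le8(M+1)(1+2vs)^M.$$

*Proof.* Let $\tau:(\mathbb P^1)^M\to\Pi$ be the quotient by $G=\prod S_{n_j}$. The sheaf $\mathcal S$ is the summand of $\tau_*\overline{\mathbb Q}_\ell$ for a character $G\to\{\pm1\}$. Let $X_h\subset\Pi$ be cut out by $h$ general sections of $\mathcal L$, and put $\tilde X_h=\tau^{-1}X_h$.

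*Smoothness of $\tilde X_h$.* Stratify $(\mathbb P^1)^M$ by which coordinates coincide within each of the $s$ blocks. On a stratum of dimension $b$, the differential of $\tau$ has rank $b$, since the polynomials $f/(t-x)$ for distinct roots $x$ of $f$ are independent.

As $\mathcal L$ is very ample, the tuples of sections that vanish at a given point of this stratum with Jacobian of rank less than $h$ have codimension $h+\max(0,b-h+1)>b$. So $\tilde X_h$ is a smooth complete intersection, in every characteristic.

*Euler characteristic of $X_h$.* The tuples giving smooth complete intersections form an open subscheme of an affine space over $\mathbb Z[1/\ell]$, which is connected. By smooth proper base change, we may compute the $G$-module $H^*(\tilde X_h)$ for a general tuple over $\mathbb C$. There the alternating trace of $\sigma\in G$ is the Euler characteristic of its fixed locus.

Suppose $\sigma$ has cycles of lengths $m_1,\dots,m_b$. By Bertini's theorem, the fixed locus is a smooth intersection of $h$ hypersurfaces in $(\mathbb P^1)^b$. Their class is $H=\sum v'_am_a\omega_a$, where the $\omega_a$ are the point classes of the factors and $1\le v'_a\le v$. Its Euler characteristic is
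$$\int\prod_a(1+2\omega_a)\Big(\frac H{1+H}\Big)^h.$$
The coefficient of $H^l$ in the last factor has absolute value at most $2^l$. So the integral has absolute value at most
$$\sum_{l=0}^b2^l\binom bl2^{b-l}\,l!\,v^b\prod_am_a\le3(2v)^b\,b!\prod_am_a.$$

If $b_j$ of the cycles lie in the $j$-th block, then $b!\le s^b\prod b_j!$. Counting permutations by cycle type gives, for $x>0$,
$$\frac1{n'!}\sum_{\sigma\in S_{n'}}b(\sigma)!\,x^{b(\sigma)}\prod_am_a=\sum_{\text{compositions of }n'}x^{\#\text{parts}}\le(1+x)^{n'}.$$
Averaging over $G$ gives $|\chi(X_h,\mathcal S)|\le3(1+2vs)^M$.

By the Lefschetz theorem and duality, the Betti numbers of $\tilde X_h$ outside the middle degree sum to at most $2^M$. Hence
$$\beta_h:=\dim H^{M-h}(X_h,\mathcal S)\le4(1+2vs)^M.\tag{10}$$

*Arbitrary $Q$.* Since $\tau^{-1}U$ is smooth and affine, $H^l_c(U,\mathcal S)=0$ for $l<M$. For $0\le h\le M$, apply (B) $h$ times to the extension by zero of $\mathcal S|_U$. This gives
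$$\dim H_c^{M+h}(U,\mathcal S)\le\dim H_c^{M-h}(U\cap X_h,\mathcal S).$$

Take a general section $Q'$ and consider the affine morphism
$$\pi:\{(x,u)\in X_h\times\mathbb A^1:(Q+uQ')(x)\ne0\}\to\mathbb A^1.$$
On its source $\mathcal S[M-h+1]$ is perverse, because $\tilde X_h$ is smooth. By (A), $R\pi_!\mathcal S\in{}^pD^{\ge M-h+1}$. So $R^{M-h}\pi_!\mathcal S$ has no sections with finite support, and its stalk at $0$ embeds in its generic stalk. Thus
$$\dim H_c^{M-h}(U\cap X_h,\mathcal S)\le\dim H_c^{M-h}(X_h\setminus X_{h+1},\mathcal S)\le\beta_h+\beta_{h+1}.$$
Sum over $h$ and use (10). ∎

**Proposition 9.** *For $i>m$, with $M=w+2D-1$,*
$$|T_{\mathbf i}|\le8(M+1)\big(1+4(d+1)^2\big)^Mq^{\,w-r/2}.$$

*Proof.* Put $\mathbb A=W\times\prod_j(\mathcal M_{i_j}\times\mathcal M_{D_j-i_j})$. The scheme $Y^\circ$ is cut out of $\mathbb A$ by the $D$ coefficients $Q_1,\dots,Q_D$ of the polynomials $F_j(f)-\alpha_je_je'_j$.

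Some $i_j$ is at least $2$, because $i>m\ge k$. The group $S_{i_j}$ acts trivially on $H_c^*(\mathbb A^{i_j})$. Hence $H^*_c(\mathbb A,\mathcal S)=0$.

The variety
$$U=\Big\{(x,u)\in\mathbb A\times\mathbb P^{D-1}:\sum_hu_hQ_h(x)\ne0\Big\}$$
is an affine-space bundle over $\mathbb A\setminus Y^\circ$. So $H_c^*(U,\mathcal S)$ is a shift of $H_c^*(Y^\circ,\mathcal S)$.

Compactify each factor of $\mathbb A$ to a projective space. Homogenize $\sum u_hQ_h$ and multiply it by the equations of the hyperplanes at infinity. This presents $U$ as in Lemma 8, with multidegree $(d+1,2,\dots,2,1)$, and with $s=2k+2\le2d+2$ and $v=d+1$. Lemma 8 therefore bounds the total dimension in (4).

By Theorem 5, only degrees $l\le2w-r$ occur in (4). By Deligne [De], the eigenvalues in degree $l$ have absolute value at most $q^{l/2}$. ∎

## 6. Proof of Theorems 1 and 2

We have $M\le(2d+1)n+2c$ and $1+4(d+1)^2<(2d+3)^2$. So Proposition 9 gives, for every fixed $A$,
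$$T_{\mathbf i}\ll_A n^{-A}\mathcal E\qquad(i>m).\tag{11}$$
The case $i_j=D_j$ is the Möbius estimate of Theorem 2.

Now let the $F_j$ be irreducible. The identity $\Lambda(g)=-\sum_{e\mid g}\mu(e)\deg e$, over monic $e$, together with (11) gives
$$\sum_{f\in W(\mathbb F_q)}\prod_j\Lambda(F_j(f))=(-1)^k\sum_{i\le m}i_1\cdots i_kT_{\mathbf i}+O(\mathcal E).\tag{12}$$

### The main term

By Lemma 3, $W(\mathbb F_q)$ is exactly equidistributed modulo every polynomial of degree at most $m$. So for $i\le m$, the number $q^{-w}T_{\mathbf i}$ is the coefficient $G_{\mathbf i}$ of $u_1^{i_1}\cdots u_k^{i_k}$ in
$$G(\mathbf u)=\prod_PG_P(\mathbf u),\qquad G_P(\mathbf u)=\frac1{|P|}\sum_{x\bmod P}\ \prod_{j:\,P\mid F_j(x)}\big(1-u_j^{\deg P}\big).$$
Let $\rho_j(P)$ count the roots of $F_j$ modulo $P$. For all but finitely many $P$,
$$G_P=1-\sum_j\rho_j(P)(u_j/q)^{\deg P}.$$

Let $Z_j$ be the zeta function of the field $\mathbb F_q(t)[X]/(F_j)$, with degrees of places taken over $\mathbb F_q$. By Weil's theorem, $1/Z_j(u/q)$ is holomorphic for $|u|<q^{1/2}$ and vanishes at $u=1$. For all but finitely many $P$, its Euler factor above $P$ is $1-\rho_j(P)(u/q)^{\deg P}+O(|u/q|^{2\deg P})$.

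The Euler product for $G(\mathbf u)\prod_jZ_j(u_j/q)$ therefore converges absolutely on the polydisc $|u_j|<q^{1/2}$. Hence
$$G(\mathbf u)=G^*(\mathbf u)\prod_j(1-u_j)$$
with $G^*$ holomorphic on that polydisc. Cauchy's estimate gives $G_{\mathbf i}\ll q^{-i/3}$. Differentiating once in each variable at $\mathbf 1=(1,\dots,1)$, we get
$$(-1)^k\sum_{i\le m}i_1\cdots i_kG_{\mathbf i}=G^*(\mathbf 1)+O(q^{-m/4}).$$

It remains to identify $G^*(\mathbf 1)$. For $|u|<1$ we have $1-u=\prod_P(1-(u/q)^{\deg P})$, so
$$G^*(u,\dots,u)=\prod_PG_P(u,\dots,u)\big(1-(u/q)^{\deg P}\big)^{-k}.$$
Also $G_P(\mathbf 1)=1-\rho(P)/|P|$. If the $j$-th function field has constant field of degree $\nu_j$ over $\mathbb F_q$, Weil's theorem gives
$$\sum_{\deg P=h}\frac{\rho_j(P)-1}{|P|}=\frac{\nu_j\mathbf 1_{\nu_j\mid h}-1}h+O(q^{-h/2}).$$
The sum over $h$ converges. So the product defining $\mathfrak S$ converges, and it is nonzero unless one of its factors vanishes. Abel's theorem gives $G^*(\mathbf 1)=\mathfrak S$. Thus (12) equals $\mathfrak Sq^w+O(\mathcal E)$.

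### Proper prime powers

Let $J\subset W$ be the set of $f$ for which $F_j(f)$ has no simple zero. By Lemma 6(a), each $g_0\in L$ has a simple zero outside $\Sigma_0$, since $n-1>2N$. By (6) with $\nu=1$, the form $\Phi_j$ then has a simple zero at every point with $z\ne0$ in a neighbourhood of $(0:g_0)$. So the closure of $J$ in $\mathbb P$ misses $L$, and $\dim J\le w-N-1$.

If $F_j(f)$ is a constant times a proper prime power, then $F_j(f)=\alpha_ju^2v^3$ with $u,v$ monic. There are $O(n)$ choices for their degrees. For each choice, the variety of triples $(f,u,v)$ is quasi-finite over $J$. It is defined by equations of degree at most $2d+3$ in at most $w+D$ variables. By Bézout's inequality it has at most
$$(2d+3)^{w+D}q^{\,w-N-1}$$
rational points. Since $N+1\ge r$, these $f$ contribute $O(\mathcal E)$ to (12).

Every other nonzero term of (12) has all $F_j(f)$ irreducible and equals $D_1\cdots D_k$. This proves Theorem 2. ∎

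### Deduction of Theorem 1

Take $W=\mathcal M_n$, $w=n$ and $m=n-1$. Then $\mathcal E\ll q^{(1-\delta)n}$ with
$$\delta=\frac1{4d(d+2)}-\log_qC_d,$$
which is positive for $q>q_0(d)$. Each $F_j$ is irreducible of positive degree in $X$, so $F$ is nonzero modulo every $P$. Hence $\rho(P)\le d<|P|$, and $\mathfrak S>0$. ∎
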